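\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand\EE{\mathbb E}
\newcommand\RR{\mathbb R}
\newcommand\WW{\mathbb W}
\newcommand\LL{\mathbb L}
\newcommand\cD{\mathcal D}
\newcommand\cG{\mathcal G}
\newcommand\cI{\mathcal I}
\newcommand\cF{\mathcal F}
\newcommand\sA{\mathsf A}
\newcommand\sL{\mathsf L}
\newcommand\sP{\mathsf P}
\newcommand\bG{\mathbf G}
\newcommand\ii{\mathbf i}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Div}{Div}

\title[Height fluctuations of Dyson Brownian bridges]{Height fluctuations of Dyson Brownian bridges with arbitrary boundary conditions}
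\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $\beta\geq2$ the centered height function of the Dyson Brownian bridge converges to the Gaussian free field of the liquid region. The initial and final configurations need only be bounded and have convergent counting measures. The case $\beta=2$ is the Kenyon--Okounkov conjecture for nonintersecting Brownian bridges. The proof rests on the asymptotics of multivariate Bessel functions at a general point.
\end{abstract}

\maketitle

\section{Introduction}

A Dyson Brownian bridge is a system of $N$ diffusing particles on the line, repelling each other logarithmically at inverse temperature $\beta$, whose positions are prescribed at times $0$ and $1$. The model comes from random matrices \cite{Dy62}. For $\beta=1,2,4$ it describes the eigenvalues of a matrix Brownian motion conditioned on its initial and final spectra. For $\beta=2$ the particles are Brownian bridges conditioned not to intersect. They form a continuous counterpart of a random lozenge tiling, and their partition function is the Harish-Chandra--Itzykson--Zuber integral.

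As $N$ grows, the paths fill a deterministic liquid region, where their density and velocity solve the complex Burgers equation \cite{Ma94,GZ02,Gu04,BGH22}; see \cite{HM24} for the free energy at general $\beta$. Kenyon and Okounkov \cite{KO07} conjectured, for tilings, that the fluctuations around such a limit shape are a Gaussian free field (GFF), in the complex structure defined by the Burgers equation. Proofs for classes of domains include \cite{Ke01,BG18} and, recently, gluings of trapezoids \cite{BGG26} and simply connected polygons with connected liquid region \cite{Hu26}. For Dyson's model, Gaussian fluctuations are known when the final configuration is left free, which after a change of variables is the same as sending all particles to one point \cite{Sp98,Is01,Be08}. Related results are in \cite{Du18} and, for the Airy$_\beta$ line ensemble, in \cite{GZ26}. When both ends are general, the results closest to ours concern $\beta=2$ and regular data: rigidity and edge universality \cite{Hu20}, and concentration and local statistics \cite{AH23}. We know of no central limit theorem in the literature for the height function of these bridges with two general ends, even at $\beta=2$.

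This paper proves the GFF limit for all $\beta\geq2$ and all bounded boundary conditions whose counting measures converge. The limiting measures may have atoms or singular parts, the configurations may have outliers, and no rate of convergence is assumed. The liquid region may be disconnected, and its boundary may have cusps or points of tangency. Our method does not cover $\beta<2$.

The viewpoint of asymptotics at a general point comes from the work of Li \cite{Li21} on rail-yard graphs, which builds on \cite{BG15}. There a Schur generating function is expanded at a point with unequal coordinates. Its logarithmic derivative in each variable is asymptotically a function $Q'$ of that variable alone. Differential operators conjugated by the Vandermonde determinant then express the limit shape through $Q'+W$, where $W$ is the Stieltjes transform of the base point. We prove an analogous factorization for multivariate Bessel functions, taking the random particle configuration itself as the base point. The explicit formulas of \cite{Li21} are not available here, so we obtain the factorization from symmetry and convexity, with an error that is only $o(1)$. This turns out to suffice for fluctuations. When the second order operator is applied twice, the errors from the two ends of the bridge enter only through their product, and we show that this product has vanishing variance.

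Several other ingredients have earlier sources. The form of the limiting drift is that of \cite{Ma94,Hu20}. The passage from tilted means to a central limit theorem is Johansson's \cite{Jo98}, and forward and backward drifts are standard for reciprocal processes \cite{Za86}. The estimate on the product of errors is a Boltzmann--Gibbs principle in the sense of \cite{BR84}, and its proof uses the forward--backward martingales of \cite{LZ88}. Our linear response bounds are related to the random walk representations of \cite{NS97,EY15} and to the contraction estimates of \cite{MS24}.

The sections are arranged in the following way. Section \ref{s:bk} introduces the model and collects identities and variance bounds valid for each $N$. Section \ref{s:ls} treats the limit shape and the Bessel function at a general point; its main results are Theorems \ref{t:lln} and \ref{t:drift}. Section \ref{s:fl} treats the fluctuations and ends with the main result of the paper, Theorem \ref{t:gff}. Appendix \ref{s:app} contains three auxiliary lemmas.

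\section{Background}\label{s:bk}

This section introduces Bessel functions, the bridge and its height function, and proves the finite-$N$ facts that we need. Fix $\beta\geq2$, and put
\[
\sigma^2=\frac{2}{\beta N},\qquad \WW=\{x\in\RR^N:x_1<\dots<x_N\},\qquad \Delta(x)=\prod_{i<j}(x_j-x_i),
\]
\[
H_i(x)=\frac1N\sum_{j\neq i}\frac1{x_i-x_j},\qquad \cD=\frac{\sigma^2}{2}\sum_i\partial_i^2+\sum_iH_i\partial_i .
\]
We write $|\cdot|$ for the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix. Constants $C$ do not depend on $N$. They may depend on test functions and on a compact subinterval of $(0,1)$ containing the times considered. The symbol $\phi[y_1,\dots,y_p]$ is the divided difference of $\phi$ in its space variable.

\subsection{Multivariate Bessel functions}

Let $s_{ij}$ exchange $x_i$ and $x_j$, and let
\[
T_i=\partial_i+\frac\beta2\sum_{j\neq i}\frac{1-s_{ij}}{x_i-x_j}
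\]
be the Dunkl operators. The Dunkl kernel $E(x,z)$ is the analytic solution of $T_iE=z_iE$, $1\le i\le N$, with $E(0,z)=1$. R\"osler \cite{Ro99} proved that for $z\in\RR^N$,
\begin{equation}\label{e:ros}
E(x,z)=\int e^{\la x,\eta\ra}\nu_z(d\eta),
\end{equation}
where $\nu_z$ is a probability measure on the convex hull of the permutations of $z$. The Bessel function $J(x,z)$ is the average of $E(x,z)$ over the permutations of $z$. It is symmetric in $x$. For $\beta=2$ it extends the Schur polynomials, since
\[
\frac{s_\lambda(e^{x_1},\dots,e^{x_N})}{s_\lambda(1,\dots,1)}=J\big(x,(\lambda_i+N-i)_i\big)\prod_{i<j}\frac{x_i-x_j}{e^{x_i}-e^{x_j}}.
\]
In that case $2N\cD=\Delta^{-1}\circ\sum_i\partial_i^2\circ\Delta$, the additive form of the operator $\cD_2$ of \cite{Li21}.

\subsection{Dyson Brownian bridges}

Dyson Brownian motion solves $dx=H(x)dt+\sigma dB$. From any point of $\overline\WW$ there is a unique strong solution, and it lies in $\WW$ at all positive times; see \cite{CL97} and \cite[Section 4.3]{AGZ}. By \cite{Ro98,RV98}, its transition density with respect to $\Delta(z)^\beta dz$ is the symmetric kernel
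\[
p_t(x,z)=c_{N,t}\exp\Big(-\frac{|x|^2+|z|^2}{2\sigma^2t}\Big)J\Big(x,\frac{z}{\sigma^2t}\Big).
\]
The semigroup $e^{t\cD}$ preserves symmetric Schwartz functions and acts on them smoothly in $t\geq0$, because the Dunkl transform turns it into multiplication by a Gaussian.

\begin{definition}
Let $a,b\in\overline\WW$. The \emph{Dyson Brownian bridge} from $a$ to $b$ is the continuous process for which $(x(t_1),\dots,x(t_m))$, $0<t_1<\dots<t_m<1$, has density
\[
p_1(a,b)^{-1}\,p_{t_1}(a,x^1)\,p_{t_2-t_1}(x^1,x^2)\cdots p_{1-t_m}(x^m,b)
\]
with respect to $\prod_l\Delta(x^l)^\beta dx^l$ on $\WW^m$. Its filtration is denoted by $(\cF_t)$.
\end{definition}

Define the forward and backward drifts
\[
V^+(t,x)=\sigma^2\nabla\log p_{1-t}(x,b),\qquad V^-(t,x)=-\sigma^2\nabla\log p_t(a,x).
\]
The bridge is a Doob transform of Dyson Brownian motion, so on $[0,1)$
\begin{equation}\label{e:sde}
dx=(H+V^+)\,dt+\sigma\,dB.
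\end{equation}
Its space-time generator is $\cG=\partial_t+\cD+\la V^+,\nabla\ra$. The reversed process $x(1-t)$ is the bridge from $b$ to $a$, with forward drift $-V^-(1-t,\cdot)$. Thus every statement about $V^+$ has a counterpart for $V^-$.

The following is our only hypothesis.

\begin{assumption}\label{ap}
The boundary conditions $a=a^N$ and $b=b^N$ lie in $[-L,L]^N$, with $L$ independent of $N$. The measures $\frac1N\sum_i\delta_{a_i}$ and $\frac1N\sum_i\delta_{b_i}$ converge weakly to $\mu_a$ and $\mu_b$.
\end{assumption}

\subsection{Counting measure and height function}

Define
\[
\mu^N_t=\frac1N\sum_i\delta_{x_i(t)},\qquad h_N(t,y)=\#\{i:x_i(t)>y\}.
\]
For bounded continuous $\psi$, let $F_\psi(x)=\sum_i\int_0^{x_i}\psi(y)dy$. Then
\[
\int\big(h_N(t,y)-\EE h_N(t,y)\big)\psi(y)\,dy=F_\psi(x(t))-\EE F_\psi(x(t)).
\]

\subsection{Differential operators}

For a vector field $Y=(Y_i)$ on $\WW$, set
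\[
(\sL Y)_i=\frac1N\sum_{j\neq i}\frac{Y_i-Y_j}{(x_i-x_j)^2},\qquad
\Gamma_i[Y]=\sigma^2\partial_iY_i+\frac1N\sum_{j\neq i}\frac{Y_i-Y_j}{x_i-x_j}.
\]
The matrix $\sL=-\nabla H$ is symmetric and positive semidefinite, and its rows sum to zero. Let
\[
\sA=-\nabla(H+V^+)=\sL-\nabla V^+,\qquad
U=\frac{\sigma^2}{2}\sum_i\partial_iH_i+\frac{|H|^2}{2}=\frac{1-2/\beta}{N^2}\sum_{i<j}\frac1{(x_i-x_j)^2}.
\]
The matrix $\sA$ is symmetric. Since $\beta\geq2$, the function $U$ is convex on $\WW$.

\begin{lemma}\label{l:V}
Write $V^+=(v-x)/(1-t)$.
\begin{enumerate}
\item We have $|v_i|\leq L$, and $v_i\leq v_j$ when $x_i<x_j$. For fixed $N$, all spatial derivatives of $v$ are bounded on compact time intervals.
\item We have $|\Gamma_i[V^+]|\leq C$.
\item We have $\cG V^+=\sL V^+$ and $\cG\sA=\sA^2-\nabla^2U$.
\item The off-diagonal entries of $\sA$ are nonpositive, and each row sums to $1/(1-t)$. In particular $\sA$ is positive definite.
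\end{enumerate}
\end{lemma}

\begin{proof}
Let $J=J(x,b/(\sigma^2(1-t)))$, so that $v=\sigma^2(1-t)\nabla\log J$. By \eqref{e:ros}, the derivatives of $\log J$ are cumulants of a compactly supported measure. This gives the bounds in (1) and shows that $\log J$ is convex. Hence $\la v(x)-v(s_{ij}x),x-s_{ij}x\ra\geq0$, and by symmetry the left side is $2(v_i-v_j)(x_i-x_j)$.

Since $E>0$, we have $0\leq\sigma^4(1-t)^2T_i^2J/J\leq L^2$. Using the symmetry of $J$, the middle expression equals $v_i^2+(1-t)\Gamma_i[v]$. Also $0\le\Gamma_i[x]\leq1$, and (2) follows.

The functions $S_0=\sigma^2\log p_{1-t}(\cdot,b)$ and $S=S_0+\frac1N\log\Delta$ satisfy
\[
\partial_tS_0+\cD S_0+\tfrac12|\nabla S_0|^2=0,\qquad
\partial_tS+\tfrac{\sigma^2}{2}\sum_i\partial_i^2S+\tfrac12|\nabla S|^2=U.
\]
Here $\nabla S_0=V^+$ and $\nabla^2S=-\sA$. Differentiating the first equation once and the second twice gives (3).

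The sign in (4) is Lemma \ref{l:mtp}. The row sums follow because $H$ and $v$ are unchanged when a constant is added to all the $x_i$.
\end{proof}

For $\phi\in C_c^\infty((0,1)\times\RR)$, write $\phi Y$ for the field $(\phi(t,x_i)Y_i)_i$.

\begin{lemma}\label{l:prod}
Let $Y=V^+$ or $Y=(1,\dots,1)$. With the derivatives of $\phi$ evaluated at $(t,x_i)$,
\begin{equation}\label{e:prod}
\big((\cG-\sL)(\phi Y)\big)_i=\Big(\phi_t+\phi_yV_i^++\frac{\sigma^2}2\phi_{yy}\Big)Y_i+\phi_y\Gamma_i[Y]+\frac1N\sum_{j\neq i}\phi[x_i,x_i,x_j]Y_j .
\end{equation}
The right side is bounded by $C$.
\end{lemma}

\begin{proof}
Use $(\cG-\sL)Y=0$, the product rule for $\cG$, and the identity
\[
\phi(x_i)-\phi(x_j)=\phi_y(x_i)(x_i-x_j)-\phi[x_i,x_i,x_j](x_i-x_j)^2.
\]
The bound follows from Lemma \ref{l:V} and from $|\phi[y,y,z]|\leq C/(1+|z|)$.
\end{proof}

The next lemma describes the effect of applying $\cD$ once and twice. For $\psi\in C_c^\infty(\RR)$, put
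\[
M_p(\psi)=\frac1{pN^{p-1}}\sum_{i_1,\dots,i_p=1}^N\psi[x_{i_1},\dots,x_{i_p}].
\]
We call a function of $x$ a \emph{remainder} if it is a linear combination, with coefficients bounded in $N$, of finitely many averages $N^{-p}\sum\kappa(x_{i_1},\dots,x_{i_p})$ of fixed bounded continuous kernels $\kappa$.

\begin{lemma}\label{l:vir}
Let $\Psi_\pm(t,\cdot)$ be positive symmetric Schwartz functions solving $\partial_t\Psi_\pm=\mp\cD\Psi_\pm$ on a time interval. Let $\EE_t$ denote integration against $\Psi_+\Psi_-\Delta^\beta dx$ on $\WW$, and put $\widetilde V^\pm=\pm\sigma^2\nabla\log\Psi_\pm$. Then for $\psi\in C_c^\infty(\RR)$,
\begin{align}
\frac d{dt}\EE_tF_\psi&=\EE_t\Big[\sum_i\psi(x_i)\widetilde V_i^\pm\pm\cD F_\psi\Big],\label{e:d1}\\
\frac{d^2}{dt^2}\EE_tF_\psi&=\EE_t\Big[\sum_i\psi'(x_i)\widetilde V_i^+\widetilde V_i^-+\cD^2F_\psi\Big].\label{e:d2}
\end{align}
Moreover, $\cD F_\psi-M_2(\psi)$ and $\cD^2F_\psi-M_3(\psi')$ are remainders.
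\end{lemma}

\begin{proof}
Write $F=F_\psi$, and take all integrals with respect to $\Delta^\beta dx$. The operator $\cD$ is symmetric for this measure, and $[\cD,F]=\sigma^2\la\nabla F,\nabla\ra+\cD F$. This gives \eqref{e:d1}. Next,
\[
\big[\cD,\la\nabla F,\nabla\ra\big]=\sigma^2\sum_{i,j}(\partial_i\partial_jF)\partial_i\partial_j+\la\cD\nabla F+\sL\nabla F,\nabla\ra .
\]
Integrate the second order term by parts, and use $\nabla\cD F=\cD\nabla F-\sL\nabla F$. We obtain
\[
\frac d{dt}\int\Psi_-\la\nabla F,\nabla\Psi_+\ra
=-\sigma^2\int\la\nabla\Psi_-,\nabla^2F\,\nabla\Psi_+\ra-\int\Psi_-\la\nabla\cD F,\nabla\Psi_+\ra .
\]
Multiply by $\sigma^2$ and add $\frac d{dt}\EE_t\cD F=\EE_t[\la\nabla\cD F,\widetilde V^+\ra+\cD^2F]$. The result is \eqref{e:d2}.

Symmetrizing the drift term gives $\cD F=M_2(\psi)+(\frac1\beta-\frac12)\frac1N\sum_i\psi'(x_i)$. In the same way, up to a remainder,
\[
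\cD^2F=\frac1{2N^2}\sum_{i,j,k}\big(\psi[x_i,x_i,x_j,x_k]+\psi[x_i,x_j,x_j,x_k]\big).
\]
This is $M_3(\psi')$, because $\psi'[x,y,z]=\psi[x,x,y,z]+\psi[x,y,y,z]+\psi[x,y,z,z]$.
\end{proof}

\subsection{Variance estimates}

Fields are evaluated along the path $(t,x(t))$. For a vector or matrix valued process $Y$, write
\[
\|Y\|^2=\EE\int_0^1|Y|^2dt,\qquad (\cI Y)(t)=\int_t^1Y\,ds.
\]
For $0<r\leq t<1$, let $\sP(t,r)$ solve $\partial_t\sP=-\sA\sP$ with $\sP(r,r)=I$. By Lemma \ref{l:V}(4),
\begin{equation}\label{e:P}
\sP(t,r)\ \text{ is }\ \frac{1-t}{1-r}\ \text{ times a doubly stochastic matrix.}
\end{equation}
Since $\sA\geq0$ and $\WW$ is convex, the distance between two solutions of \eqref{e:sde} with the same noise does not increase. Each path stays in a compact subset of $\WW$ during $[r,t]$. Hence $\sP(t,r)$ is the derivative of $x(t)$ with respect to $x(r)$, and this derivative may be taken under expectations.

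\begin{lemma}\label{l:resp}
Every square integrable function $\Theta$ of the path can be written as $\Theta=\EE\Theta+\sigma\int_0^1\la w,dB\ra$ with $w$ adapted. Put $\xi_t=\int_0^t\sP(t,r)w_r\,dr$, so that $\dot\xi=w-\sA\xi$.
\begin{enumerate}
\item If $\Theta$ is a $C^1$ function of $x(t_1),\dots,x(t_m)$ with bounded gradient, then $w_r$ is the gradient of $\EE[\Theta|\cF_r]$ in $x(r)$, and
\[
w_r=\EE\Big[\sum_{l:\,t_l>r}\sP(t_l,r)^T\nabla_{x(t_l)}\Theta\ \Big|\ \cF_r\Big].
\]
\item If $F\in C^1$ has bounded gradient, then $\Cov(\Theta,F(x(t)))=\sigma^2\EE\la\xi_t,\nabla F(x(t))\ra$.
\item We have $\|\dot\xi\|\leq\|w\|$ and $\|\sA\xi\|\leq2\|w\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the setting of (1), between the times $t_l$ the martingale $\EE[\Theta|\cF_r]$ is a smooth function of $(r,x(r))$. It\^o's formula and the remarks above give the representation and (1). Such variables are dense in $L^2$, so the representation holds in general. Part (2) follows from (1) applied to $F(x(t))$ and the It\^o isometry.

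For (3), suppose first that $w$ vanishes near $t=0$. By Lemma \ref{l:V}(3), the drift of $\la\xi,\sA\xi\ra$ is
\[
2\la w-\sA\xi,\sA\xi\ra+|\sA\xi|^2-\la\xi,\nabla^2U\,\xi\ra\ \leq\ |w|^2-|\dot\xi|^2 .
\]
The process $\la\xi,\sA\xi\ra$ is nonnegative and starts from $0$. Localization and monotone convergence give $\|\dot\xi\|\leq\|w\|$. For general $w$, apply this to $w\mathbf 1_{[\delta,1]}$ and use Fatou's lemma as $\delta\to0$. Finally, $\sA\xi=w-\dot\xi$.
\end{proof}

For a vector field $Z$, define
\[
\Div Z=\sigma^2\sum_i\partial_iZ_i+\la Z,2H+V^+-V^-\ra .
\]

\begin{lemma}\label{l:LZ}
Let $Z(t,x)$ be smooth and bounded, and let $0<s<t<1$. Then
\[
\EE\Big(\int_s^t\Div Z\,dr\Big)^2\leq4\sigma^2\|Z\|^2,\qquad \EE|x(t)-x(s)|^2\leq CN(t-s).
\]
\end{lemma}

\begin{proof}
A Stratonovich integral changes sign under time reversal. Compute it from \eqref{e:sde} and from the equation of the reversed bridge:
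\begin{align*}
\int_s^t\la Z,\circ\, dx\ra&=\int_s^t\Big(\la Z,H+V^+\ra+\frac{\sigma^2}2\sum_i\partial_iZ_i\Big)dr+I^+,\\
-\int_s^t\la Z,\circ\, dx\ra&=\int_s^t\Big(\la Z,H-V^-\ra+\frac{\sigma^2}2\sum_i\partial_iZ_i\Big)dr+I^-.
\end{align*}
Here $I^\pm$ are It\^o integrals in the two directions of time, each with second moment $\sigma^2\EE\int_s^t|Z|^2dr$. Adding the two lines gives the first bound.

Since $\cG|x|^2\leq N+(NL^2-|x|^2)/(1-t)$, we have $\EE|x(t)|^2\leq CN$, and so $\EE|V^\pm|^2\leq CN$. Subtracting the two lines, with $Z$ a coordinate vector, and summing over the coordinates gives the second bound.
\end{proof}

\begin{corollary}\label{c:conc}
Let $\psi$ be bounded and continuous, and let $X_t=F_\psi(x(t))-\EE F_\psi(x(t))$. Then
\[
\EE X_t^2\leq\EE\mu_t^N(\psi^2),\qquad \log\EE e^{X_t}\leq\tfrac12N\sigma^2\sup\psi^2 .
\]
If $\psi'$ is also bounded, then $\EE(X_t-X_s)^2\leq C|t-s|(\sup\psi^2+\sup\psi'^2)$.
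\end{corollary}

\begin{proof}
Recall that $N\sigma^2\leq1$. By Lemma \ref{l:resp}(1) and \eqref{e:P}, the integrand representing $X_t$ satisfies $|w_r|^2\leq N\EE[\mu_t^N(\psi^2)|\cF_r]$. This gives the first two bounds.

For the third, take $\Theta=X_t-X_s$. By Lemma \ref{l:resp}(2),
\[
\|w\|^2=\EE\la\xi_t-\xi_s,\nabla F_\psi(x(t))\ra+\EE\la\xi_s,\nabla F_\psi(x(t))-\nabla F_\psi(x(s))\ra .
\]
By Lemmas \ref{l:resp}(3) and \ref{l:LZ}, the right side is at most $C\|w\|\sqrt{N|t-s|}\,(\sup|\psi|+\sup|\psi'|)$. It remains to use $\EE\Theta^2=\sigma^2\|w\|^2$.
\end{proof}

\begin{corollary}\label{c:var}
Let $\Phi(t,x)$ be smooth and bounded, with bounded spatial gradient. Suppose that $\nabla\Phi=\sA Y+Z$ on $\WW$ with $Y,Z$ continuous, and that $\Phi,Y,Z$ vanish for $t$ outside a compact subset of $(0,1)$. Then
\[
\Var\Big(\int_0^1\Phi\,dt\Big)\leq\sigma^2\big(2\|Y\|+\|\cI Z\|\big)^2 .
\]
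\end{corollary}

\begin{proof}
Apply Lemma \ref{l:resp} to $\Theta=\int_0^1\Phi\,dt$, whose variance is $\sigma^2\|w\|^2$. Integrating by parts in time,
\[
\|w\|^2=\EE\int_0^1\la\xi,\nabla\Phi\ra dt=\EE\int_0^1\big(\la\sA\xi,Y\ra+\la\dot\xi,\cI Z\ra\big)dt\leq\|w\|\big(2\|Y\|+\|\cI Z\|\big).\qedhere
\]
\end{proof}

\section{Limit shape for arbitrary boundary conditions}\label{s:ls}

Here we show that the limit shape does not depend on $\beta$, and we find the logarithmic derivatives of the Bessel function at a typical configuration of the bridge. These are Theorems \ref{t:lln} and \ref{t:drift}. Assumption \ref{ap} is in force from now on.

\subsection{Limit shape}

We start from the known case.

\begin{proposition}[\cite{GZ02,Gu04,BGH22}]\label{p:two}
Let $\beta=2$. There are self-adjoint elements $\mathsf a,\mathsf b$ of a von Neumann algebra with tracial state $\tau$, having laws $\mu_a,\mu_b$, with the following property. For each $t\in(0,1)$, the measure $\mu_t^N$ converges weakly in probability to the free convolution of the law of $\mathsf y_t=(1-t)\mathsf a+t\mathsf b$ with the semicircle law of variance $t(1-t)$.
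\end{proposition}

See \cite[Sections 1--2]{Hu20} for a summary. In \cite{Gu04} the measures $\mu_a,\mu_b$ have finite logarithmic energy. This restriction is absent from \cite{BGH22}. It can also be removed by approximating the endpoints, since the bridge contracts distances and the set of joint laws of $(\mathsf a,\mathsf b)$ is compact.

The limit measure has a density $\rho(t,\cdot)=\rho_t$ supported in $[-L-1,L+1]$ (see \cite{Bi97}). Put
\[
h(t,y)=\int_y^\infty\rho(t,z)\,dz,\qquad G(t,z)=\int\frac{\rho(t,y)}{z-y}\,dy .
\]
For real $y$, $G(t,y)$ denotes the boundary value from above, so $\Im G=-\pi\rho$.

\begin{definition}
The \emph{liquid region} is $\Omega=\{(t,y)\in(0,1)\times\RR:\rho(t,y)>0\}$. Its section at time $t$ is $\Omega_t$.
\end{definition}

The next lemma is essentially in \cite{Gu04}. We recall the argument.

\begin{lemma}\label{l:reg}
The function $\rho$ is continuous on $(0,1)\times\RR$, and $\pi\rho\leq(t(1-t))^{-1/2}$. The functions $h$ and $G$ are real analytic on $\Omega$, and $G(t,\cdot)$ continues analytically across $\Omega_t$.
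\end{lemma}

\begin{proof}
Let $s=t(1-t)$ and $g(\omega)=\tau((\omega-\mathsf y_t)^{-1})$. Consider the equation $\omega+sg(\omega)=z$ with $\Im\omega>0$. By \cite{Bi97}, it has a unique root if $\Im z>0$ or $z\in\Omega_t$, it has no root for other real $z$, and $G(t,z)=g(\omega)$.

For $z\in\Omega_t$, taking imaginary parts gives $\Im\omega=\pi s\rho$ and $s\tau(|\omega-\mathsf y_t|^{-2})=1$. Therefore $|G|\leq s^{-1/2}$, and
\[
\Re\big(1+sg'(\omega)\big)=2s(\Im\omega)^2\,\tau(|\omega-\mathsf y_t|^{-4})>0.
\]
By the implicit function theorem, $\Omega$ is open and $\omega$ is analytic in $(t,z)$ near $\Omega$. So are $G$ and
\[
\int\log(z-y)\rho(t,y)\,dy=\tau(\log(\omega-\mathsf y_t))+\tfrac s2G^2,
\]
whose imaginary part on $\Omega$ is $\pi h$. Finally, if points with $\rho\geq c>0$ converge in $(0,1)\times\RR$, their roots have a limit point with $\Im\omega>0$, so the limit lies in $\Omega$. Hence $\rho$ is continuous.
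\end{proof}

On $\Omega$, define
\[
u=\frac{\partial_th}{\rho},\qquad Q^\pm=u\mp\Re G,\qquad f=Q^++G=u-\ii\pi\rho .
\]
The \emph{complex slope} $f=Q^++G$ plays the part of $Q'+W$ in \cite{Li21}.

\begin{theorem}\label{t:lln}
For every $\beta\geq2$ and $t\in(0,1)$, the measure $\mu_t^N$ converges weakly in probability to $\rho_t$.
\end{theorem}

\begin{proof}
Let $\ell=\mu_t^N(g)$, where $g\in C^1$, $|g|\leq\frac12$ and $|g'|\leq1$. Let $e_\beta(z)$ be the mean of $\ell$ for the bridge from $a$ to $z$. By Corollary \ref{c:conc} and Proposition \ref{p:two}, it suffices to prove that $e_\beta(b)-e_2(b)\to0$.

Put $d(z)=\min(1,|z-b|/\sqrt N)$. The reversed bridge contracts distances and $e_\beta$ is continuous on $\overline\WW$. Hence $|e_\beta(z)-e_\beta(b)|\leq d(z)$. For Dyson Brownian motion started at $a$, with no conditioning, define
\[
\Lambda_\beta(K,s)=\frac{\sigma^2}N\log\EE\exp\Big(\frac N{\sigma^2}\big(s\ell-Kd(x(1))\big)\Big).
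\]
Let $K\geq2$ and $0<s\leq1$. Condition on $x(1)$, and use Jensen's inequality and the exponential bound of Corollary \ref{c:conc}, which holds for all endpoints. This gives
\begin{equation}\label{e:sand}
\Lambda_\beta(K+s,0)\leq\Lambda_\beta(K,s)-se_\beta(b)\leq\Lambda_\beta(K-s,0)+s^2 .
\end{equation}

We now use Lemma \ref{l:BD} twice. First, run the controlled equations for $\beta$ and for $2$ with the same noise and control. The solutions $x,x'$ satisfy $\la x-x',H(x)-H(x')\ra\leq0$, and their noise coefficients differ by at most $N^{-1/2}$. Thus $\EE|x(r)-x'(r)|^2\leq1$ for $r\le1$, and
\begin{equation}\label{e:cmp}
|\Lambda_\beta(K,s)-\Lambda_2(K,s)|\leq(K+s)N^{-1/2}.
\end{equation}
The same holds for $s=0$.

Second, take the control $-\lambda(x-b)$ with $\lambda\geq1$. We have $2\la x,H\ra=N-1$ and $\la b,H\ra\geq0$. So $m(r)=\frac1N\EE|x(r)-b|^2$ satisfies $m'\leq-2\lambda m+1$, and $m(1)+\int_0^1m\leq C/\lambda$. It follows that $\Lambda_\beta(K,0)\geq-C(K\lambda^{-1/2}+\lambda)$. With $\lambda=K^{2/3}$ we get $\Lambda_\beta(K,0)\geq-CK^{2/3}$ for all $K\geq1$.

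The function $\Lambda_\beta(\cdot,0)$ is convex, nonincreasing and zero at $0$. Its slope on $[K-1,\infty)$ is therefore at least $-CK^{-1/3}$. Together with \eqref{e:sand} and \eqref{e:cmp}, this yields
\[
|e_\beta(b)-e_2(b)|\leq C\Big(s+K^{-1/3}+\frac K{s\sqrt N}\Big).
\]
Choose $K=N^{3/10}$ and $s=N^{-1/10}$.
\end{proof}

\subsection{The Bessel function at a general point}

Up to a linear term and a scaling, $V_i^\pm$ is the logarithmic derivative of a Bessel function in its $i$th variable. We show that asymptotically it depends on that variable only.

\begin{theorem}\label{t:drift}
Let $t\in(0,1)$, and let $K\subset\Omega_t$ be compact. Then, in probability,
\[
\max_{i:\,x_i(t)\in K}\big|V_i^\pm(t,x(t))-Q^\pm(t,x_i(t))\big|\longrightarrow0 .
\]
\end{theorem}

\begin{proof}
By time reversal it is enough to treat $V^+$. Let $\psi\in C_c^\infty(\Omega_t)$ and $j(r)=\frac1N\sum_i\psi(x_i(r))V_i^+$. Let $\delta$ be so small that $[t,t+\delta]\times\operatorname{supp}\psi\subset\Omega$. The process $F_\psi(x(r))/N$ has drift $j+\cD F_\psi/N$, and its martingale part has variance $O(N^{-2})$. Also
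\[
\frac12\iint\psi[y,z]\rho_r(y)\rho_r(z)\,dy\,dz=\int\psi\,\Re G\,\rho_r\,dy.
\]
So Theorem \ref{t:lln} gives, in $L^1$,
\[
\int_t^{t+\delta}j\,dr\longrightarrow\int_t^{t+\delta}\!\!\int\psi\,Q^+\rho\,dy\,dr .
\]
The columns of $\sL$ sum to zero, so $|\cG j|\leq C$ by Lemma \ref{l:prod}. Hence $j(t)$ differs from $\delta^{-1}\EE[\int_t^{t+\delta}j\,dr|\cF_t]$ by at most $C\delta$. Letting $N\to\infty$ and then $\delta\to0$, we find $j(t)\to\int\psi Q^+\rho_t$ in $L^1$.

Equivalently, $\frac1N\sum_i\psi(x_i)v_i\to\int\psi\bar v\rho_t$, where $\bar v(y)=y+(1-t)Q^+(t,y)$. Fix $y\in K$ and a small $\eta>0$. Choose $\psi\geq0$ supported in $(y+\eta,y+2\eta)$ with $\int\psi\rho_t=1$. By the monotonicity in Lemma \ref{l:V}(1), with probability tending to one, $v_i\leq\bar v(y)+C\eta$ for all $i$ with $x_i\leq y+\eta$. In the same way, $v_i\geq\bar v(y)-C\eta$ when $x_i\geq y-\eta$. Cover $K$ by finitely many intervals $(y-\eta,y+\eta)$, and let $\eta\to0$.
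\end{proof}

In particular $|Q^+|\leq(L+|y|)/(1-t)$, so $Q^+\rho$, extended by zero, is continuous on $(0,1)\times\RR$. Compact subsets of $\Omega_t$ carry all but an arbitrarily small part of $\rho_t$. Therefore, if $\kappa(y,z)$ is continuous and $|\kappa|\leq C/(1+|z|)$, then
\begin{equation}\label{e:ker}
\frac1N\sum_j\kappa(y,x_j(t))V_j^+\longrightarrow\int\kappa(y,z)Q^+(t,z)\rho(t,z)\,dz
\end{equation}
in probability, locally uniformly in $y$.

For $\phi\in C_c^\infty(\Omega)$, define the error fields $\zeta^\pm=\zeta^\pm_\phi$ by
\[
\zeta_i^\pm=\phi(t,x_i)\big(V_i^\pm-Q^\pm(t,x_i)\big).
\]
The following proposition strengthens Theorem \ref{t:drift}. Its proof also recovers the complex Burgers equation of \cite{Ma94,Gu04}.

\begin{proposition}\label{p:err}
We have
\[
\|\zeta^\pm\|^2+\sigma^2\|\nabla\zeta^\pm\|^2+\|\cI(\sL\zeta^\pm)\|^2=o(N).
\]
Moreover, $f_t+ff_y=0$ on $\Omega$.
\end{proposition}

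\begin{proof}
We treat the sign $+$ first and omit it from the notation. Theorem \ref{t:drift} and bounded convergence give $\|\zeta\|^2=o(N)$. Put $R=(\cG-\sL)\zeta$. Apply Lemma \ref{l:prod} to $\phi$ with $Y=V$, and to $\phi Q$ with $Y=(1,\dots,1)$. This shows that $|R_i|\leq C$. Since $\zeta$ vanishes near $t=0$ and $t=1$, It\^o's formula for $|\zeta|^2$ gives
\begin{equation}\label{e:en}
\sigma^2\|\nabla\zeta\|^2+2\EE\int_0^1\la\zeta,\sL\zeta\ra dt=-2\EE\int_0^1\la\zeta,R\ra dt=o(N).
\end{equation}

Next we identify $R$. On $\Omega$, let $\gamma(t,y)=\int Q[y,z]\rho(t,z)dz$. Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\operatorname{supp}\phi$, and write $V=\zeta_\chi+\chi Q+(1-\chi)V$. For $(t,x_i)\in\operatorname{supp}\phi$,
\[
\Gamma_i[V]=\Gamma_i[\zeta_\chi]+\frac1N\sum_{j\neq i}(\chi Q)[x_i,x_j]-\frac1N\sum_{j\neq i}\frac{(1-\chi(t,x_j))V_j}{x_i-x_j}+O(N^{-1}).
\]
By Theorem \ref{t:lln} and \eqref{e:ker}, the two sums together differ from $\gamma(t,x_i)$ by a bounded quantity that tends to zero in probability, uniformly in $i$. By the Cauchy--Schwarz inequality,
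\[
\sum_i\Gamma_i[\zeta_\chi]^2\leq2\sigma^4|\nabla\zeta_\chi|^2+4\la\zeta_\chi,\sL\zeta_\chi\ra .
\]
The expected time integral of this is $o(N)$, by \eqref{e:en} for $\chi$. We can now pass to the limit in each term of \eqref{e:prod}. Using the Leibniz rule
\[
(\phi Q)[y,y,z]=\phi(y)Q[y,y,z]+\phi_y(y)Q[y,z]+\phi[y,y,z]Q(z),
\]
we obtain
\[
\EE\int_0^1\sum_i\big|R_i+(\phi\,\mathcal E)(t,x_i)\big|^2dt=o(N),\qquad \mathcal E:=Q_t+QQ_y+\gamma_y .
\]
On the other hand $\sum_iR_i=\cG\sum_i\zeta_i$, so $\EE\int_0^1\sum_iR_i\,dt=0$. Thus $\iint\phi\,\mathcal E\rho=0$ for every $\phi$. As $\mathcal E$ is continuous, it vanishes on $\Omega$. Consequently $\|R\|^2=o(N)$.

It\^o's formula for $\zeta$ reads
\[
\int_t^1\sL\zeta\,ds=-\zeta(t,x(t))-\int_t^1R\,ds-\sigma\int_t^1\nabla\zeta\,dB .
\]
Hence $\|\cI(\sL\zeta)\|^2=o(N)$. Taking $t=0$ also gives $\EE|\int_0^1\sL\zeta\,ds|^2=o(N)$, so the estimate holds for $\int_0^t$ as well as for $\int_t^1$. Time reversal now proves the assertions for the sign $-$.

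Finally, apply It\^o's formula to $\frac1N\sum_i(z-x_i)^{-1}$ with $\Im z>0$. In the limit, by \eqref{e:ker},
\[
G_t+\partial_z\Big(\frac{G^2}2+\int\frac{Q(t,y)\rho(t,y)}{z-y}\,dy\Big)=0 .
\]
The boundary value of the integral on $\Omega$ is $QG-\gamma$. Adding the equation $\mathcal E=0$ gives $f_t+\partial_y(f^2/2)=0$.
\end{proof}

\section{Height fluctuations for arbitrary boundary conditions}\label{s:fl}

This section proves the GFF limit, Theorem \ref{t:gff}. We linearize \eqref{e:d2} under a tilt of the measure and solve the resulting elliptic equation.

\subsection{The product of the two errors}

Let $\varepsilon_i^\pm=V_i^\pm-Q^\pm(t,x_i)$ for $(t,x_i)\in\Omega$.

\begin{proposition}\label{p:BG}
Let $\phi\in C_c^\infty(\Omega)$ and $\Phi=\sum_i\phi(t,x_i)\varepsilon_i^+\varepsilon_i^-$. Then $\Var\big(\int_0^1\Phi\,dt\big)\to0$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:LZ} and Proposition \ref{p:err}, the variable $\int_0^1\Div\zeta^+dt$ has second moment at most $4\sigma^2\|\zeta^+\|^2=o(1)$. We may therefore replace $\Phi$ by $\Phi+\Div\zeta^+$.

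For fixed $N$, this function is smooth on $\RR^N$, bounded, and has bounded gradient. Indeed, $\zeta^+$ commutes with permutations and has bounded spatial derivatives of all orders, and
\[
\la\zeta^+,H\ra=\frac1N\sum_{i<j}\frac{\zeta_i^+-\zeta_j^+}{x_i-x_j}.
\]

The matrices $\nabla V^\pm$ are symmetric. Differentiation gives
\begin{align*}
\nabla\Phi&=(\nabla V^+)\zeta^-+(\nabla V^-)\zeta^++Z^{(1)},\\
\nabla\Div\zeta^+&=(-2\sL+\nabla V^+-\nabla V^-)\zeta^++Z^{(2)},
\end{align*}
where, with the functions of $(t,y)$ evaluated at $(t,x_j)$,
\[
Z_j^{(1)}=\phi_y\varepsilon_j^+\varepsilon_j^--\phi\,(Q_y^+\varepsilon_j^-+Q_y^-\varepsilon_j^+),\qquad Z_j^{(2)}=\Div(\partial_j\zeta^+).
\]
In the sum the terms containing $\nabla V^-$ cancel. Substituting $\nabla V^+=\sL-\sA$, we get
\[
\nabla(\Phi+\Div\zeta^+)=-\sA(\zeta^++\zeta^-)+\sL(\zeta^--\zeta^+)+Z^{(1)}+Z^{(2)}.
\]
By Proposition \ref{p:err}, both $\|\zeta^++\zeta^-\|^2$ and $\|\cI(\sL(\zeta^--\zeta^+))\|^2$ are $o(N)$. By Theorem \ref{t:drift}, $\|\cI Z^{(1)}\|^2\leq\|Z^{(1)}\|^2=o(N)$. Applying Lemma \ref{l:LZ} to each field $\partial_j\zeta^+$ and summing over $j$ gives
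\[
\|\cI Z^{(2)}\|^2\leq4\sigma^2\|\nabla\zeta^+\|^2=o(N).
\]
Corollary \ref{c:var} now bounds the variance by $\sigma^2\,o(N)=o(1)$.
\end{proof}

\subsection{The Green function of the liquid region}

The complex slope defines the conformal structure $|dy-f\,dt|^2$ on $\Omega$. Its Laplacian, in divergence form, is
\[
\LL k=\partial_t\Big(\frac{k_t+uk_y}{\pi\rho}\Big)+\partial_y\Big(\frac{uk_t+|f|^2k_y}{\pi\rho}\Big).
\]
The coefficient matrix is smooth and positive definite, with determinant one. The Burgers equation says that $\rho_t+(\rho u)_y=0$ and $u_t+uu_y=\pi^2\rho\rho_y$. Expanding $\LL$ and using these two relations, one finds
\begin{equation}\label{e:LL}
\pi\rho\,\LL k=k_{tt}+\partial_y\big(2uk_t+|f|^2k_y\big),\qquad \LL\big(\pi c(t)\rho\big)=c''(t).
\end{equation}

\begin{definition}
Let $\Omega^{(n)}$ be an increasing exhaustion of $\Omega$ by relatively compact smooth open sets. Let $\bG_n$ be the Dirichlet Green function of $-\LL$ on $\Omega^{(n)}$, with respect to $dt\,dy$. The \emph{Green function} of $\Omega$ is the increasing limit $\bG=\lim\bG_n$, extended by zero outside $\Omega\times\Omega$. The \emph{Gaussian free field} on $\Omega$ is the centered Gaussian field with covariance $\bG$.
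\end{definition}

The limit does not depend on the exhaustion, and it vanishes for points in different components of $\Omega$.

\begin{lemma}\label{l:green}
For $s,t\in(0,1)$,
\begin{equation}\label{e:sum}
\int\bG\big((t,y),(s,z)\big)\,dz=\pi\rho(t,y)\big(\min(s,t)-st\big).
\end{equation}
Let $\varphi_1,\dots,\varphi_m$ be bounded. Suppose that $|k|\leq Ct(1-t)\rho$ and that $-\LL k=\sum_l\varphi_l(y)\delta_{t_l}(t)$ as distributions on $\Omega$. Then $k$ has a continuous version, and this version is
\[
k(t,y)=\sum_l\int\bG\big((t,y),(t_l,z)\big)\varphi_l(z)\,dz .
\]
\end{lemma}

\begin{proof}
Let $k^{(n)}$ be the last expression with $\bG_n$ in place of $\bG$. The singularity of $\bG_n$ is logarithmic, so $k^{(n)}$ is continuous and vanishes on $\partial\Omega^{(n)}$. By Weyl's lemma, $k-k^{(n)}$ agrees almost everywhere in $\Omega^{(n)}$ with a smooth $\LL$-harmonic function. As $n$ is arbitrary, $k$ has a continuous version on $\Omega$, and the maximum principle gives
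\[
|k-k^{(n)}|\leq C\max_{\partial\Omega^{(n)}}t(1-t)\rho\qquad\text{on }\Omega^{(n)} .
\]
By Lemma \ref{l:reg}, each set $\{t(1-t)\rho\geq c\}$, $c>0$, is compact in $\Omega$. Hence $k^{(n)}\to k$.

By \eqref{e:LL}, the right side of \eqref{e:sum} satisfies the hypotheses with $m=1$, $t_1=s$ and $\varphi_1=1$. Monotone convergence proves \eqref{e:sum}. The general case then follows by dominated convergence.
\end{proof}

\subsection{The mean height under a tilt}

Fix $0<t_1<\dots<t_m<1$ and $\varphi_1,\dots,\varphi_m\in C_c^\infty(\RR)$. Put
\[
X=\sum_lF_{\varphi_l}(x(t_l)),\qquad \Theta=\frac{e^X}{\EE e^X},\qquad \widetilde\EE[\,\cdot\,]=\EE[\Theta\,\cdot\,],\qquad k_N=(\widetilde\EE-\EE)h_N .
\]
Corollary \ref{c:conc}, with the inequalities of Jensen and H\"older, gives $\EE\Theta^2\leq C$. Thus for every random variable $Y$,
\begin{equation}\label{e:tilt}
|(\widetilde\EE-\EE)Y|\leq C(\Var Y)^{1/2}.
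\end{equation}

\begin{proposition}\label{p:mean}
For every $t\in(0,1)$ and every bounded continuous $\psi$,
\[
\lim_{N\to\infty}\int k_N(t,y)\psi(y)\,dy=\frac2{\beta\pi}\sum_l\iint\bG\big((t,y),(t_l,z)\big)\psi(y)\varphi_l(z)\,dy\,dz .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: compactness and boundary values.} Apply Lemma \ref{l:resp} to $\Theta$. By \eqref{e:P}, the coordinates of $w_r$ are bounded by $C\EE[\Theta|\cF_r]$, and they vanish for $r>t_m$. Using \eqref{e:P} again, $\max_i|\xi_{t,i}|$ has $L^2$ norm at most $Ct(1-t)$, with one constant for all $t\in(0,1)$. By Lemma \ref{l:resp}(2),
\begin{equation}\label{e:apr}
\Big|\int k_N(t,y)\psi(y)\,dy\Big|\leq Ct(1-t)\big(\EE[\mu_t^N(|\psi|)^2]\big)^{1/2}\longrightarrow Ct(1-t)\int|\psi|\rho_t .
\end{equation}
For $\psi\in C_c^\infty(\RR)$, the left integral is locally equicontinuous in $t$, by \eqref{e:tilt} and Corollary \ref{c:conc}. So every subsequence has a further subsequence along which
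\[
\int k_N(t,y)\psi(y)\,dy\to\int k(t,y)\psi(y)\,dy
\]
for all $t$ and all bounded continuous $\psi$. Here $k$ is weakly continuous in $t$, and $|k|\leq Ct(1-t)\rho$ by \eqref{e:apr}. We work along such a subsequence and identify $k$.

\emph{Step 2: the terms $M_p$.} For $p=1,2,3$, define distributions $q_{N,p}$ by
\[
q_{N,p}(\phi)=\int_0^1(\widetilde\EE-\EE)M_p(\phi(t,\cdot))\,dt .
\]
By the Hermite--Genocchi formula and Fourier inversion, the kernel $\phi[y_1,\dots,y_p]$ is an integral of products $\prod_le^{\ii\lambda_ly_l}$ against a complex measure with finite absolute moments of all orders. Put $m_l=\mu_t^N(e^{\ii\lambda_ly})$. By Corollary \ref{c:conc}, the $L^4$ norm of $N(m_l-\EE m_l)$ is at most $C|\lambda_l|$. Hence
\[
N\prod_lm_l=N\prod_l\EE m_l+\sum_lN(m_l-\EE m_l)\prod_{l'\neq l}\EE m_{l'}+O_{L^2}\big(|\lambda|^2/N\big).
\]
Apply $\widetilde\EE-\EE$, and use \eqref{e:tilt}, Theorem \ref{t:lln} and Step 1. We find that $q_{N,p}\to q_p$, where
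\[
q_p(\phi)=\int_0^1\big(n_t\otimes\rho_t^{\otimes(p-1)}\big)\big(\phi[y_1,\dots,y_p]\big)\,dt,\qquad n_t=-\partial_yk(t,\cdot).
\]
By Lemma \ref{l:pl}, on $\Omega$ we have
\begin{equation}\label{e:q}
q_1=-k_y,\qquad q_3=2(\Re G)q_2-|G|^2q_1 .
\end{equation}

\emph{Step 3: the equations under the tilt.} For $t\notin\{t_1,\dots,t_m\}$, the tilted density of $x(t)$ is a constant multiple of $\Psi_+\Psi_-\Delta^\beta$, where
\begin{align*}
\Psi_+(t,x)&=p_{1-t}(x,b)\,\EE\Big[\exp\sum_{t_l>t}F_{\varphi_l}(x(t_l))\ \Big|\ x(t)=x\Big],\\
\Psi_-(t,x)&=p_t(a,x)\,\EE\Big[\exp\sum_{t_l<t}F_{\varphi_l}(x(t_l))\ \Big|\ x(t)=x\Big].
\end{align*}
These functions arise from the heat kernel by applying the semigroup and multiplying by the $e^{F_{\varphi_l}}$. They are therefore Schwartz functions, and Lemma \ref{l:vir} applies between the times $t_l$. By Lemma \ref{l:resp}(1), \eqref{e:P} and time reversal,
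\begin{equation}\label{e:dV}
\max_i|\widetilde V_i^\pm-V_i^\pm|\leq C/N .
\end{equation}
As $t$ increases through $t_l$, the drift $\widetilde V^+$ jumps by $-\sigma^2\nabla F_{\varphi_l}$. So $\widetilde\EE F_\psi(x(t))$ is continuous in $t$, and by \eqref{e:d1} its derivative jumps by $-\frac2\beta\widetilde\EE\mu_{t_l}^N(\psi\varphi_l)$.

Define the distributions
\begin{align*}
j_N^\pm(\phi)&=\int_0^1\Big(\widetilde\EE\sum_i\phi(t,x_i)\widetilde V_i^\pm-\EE\sum_i\phi(t,x_i)V_i^\pm\Big)dt,\\
\Pi_N(\phi)&=\int_0^1\Big(\widetilde\EE\sum_i\phi(t,x_i)\widetilde V_i^+\widetilde V_i^--\EE\sum_i\phi(t,x_i)V_i^+V_i^-\Big)dt .
\end{align*}
Subtract the identities \eqref{e:d1} and \eqref{e:d2} for the original measure from those for the tilted measure. Remainders are bounded and have vanishing variance by Theorem \ref{t:lln}, so by \eqref{e:tilt} they contribute $o(1)$. In the sense of distributions, we obtain
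\begin{align}
j_N^\pm&\longrightarrow k_t\mp q_2,\label{e:j}\\
\partial_y\Pi_N&\longrightarrow-k_{tt}-\partial_yq_3-\frac2\beta\,\rho\sum_l\varphi_l\delta_{t_l}.\label{e:mom}
\end{align}

\emph{Step 4: closing the equation.} Let $\phi\in C_c^\infty(\Omega)$ and $\widetilde\varepsilon_i^\pm=\widetilde V_i^\pm-Q^\pm(t,x_i)$. We use
\[
V_i^+V_i^-=\varepsilon_i^+\varepsilon_i^-+Q^-V_i^++Q^+V_i^--Q^+Q^-
\]
and the same identity with tildes. By \eqref{e:dV},
\[
\Big|\sum_i\phi(t,x_i)\big(\widetilde\varepsilon_i^+\widetilde\varepsilon_i^--\varepsilon_i^+\varepsilon_i^-\big)\Big|\leq\frac CN\Big(1+\sum_i(|\zeta_i^+|+|\zeta_i^-|)\Big).
\]
The time integral of the right side has tilted mean $o(1)$, because $\|\zeta^\pm\|^2=o(N)$ and $\EE\Theta^2\leq C$. Also $(\widetilde\EE-\EE)\int_0^1\Phi\,dt\to0$, by Proposition \ref{p:BG} and \eqref{e:tilt}. Therefore, on $\Omega$,
\[
\Pi_N-\big(Q^-j_N^++Q^+j_N^--Q^+Q^-q_{N,1}\big)\longrightarrow0 .
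\]
Insert $Q^\pm=u\mp\Re G$, \eqref{e:j} and \eqref{e:q}. The terms containing $q_2$ cancel, and
\begin{align*}
\lim\Pi_N+q_3&=2uk_t-\big(u^2-(\Re G)^2+|G|^2\big)q_1\\
&=2uk_t+|f|^2k_y .
\end{align*}
By \eqref{e:mom} and \eqref{e:LL}, this means that
\[
-\LL k=\frac2{\beta\pi}\sum_l\varphi_l\delta_{t_l}\qquad\text{on }\Omega .
\]
Lemma \ref{l:green} identifies $k$ almost everywhere. Weak continuity in $t$ then identifies $k(t,\cdot)$ for every $t$. The limit does not depend on the subsequence, so the proposition follows.
\end{proof}

\subsection{Convergence to the Gaussian free field}

\begin{theorem}\label{t:gff}
Let $\beta\geq2$, and suppose that Assumption \ref{ap} holds. Let $t_1,\dots,t_m\in(0,1)$, and let $\varphi_1,\dots,\varphi_m$ be bounded continuous functions on $\RR$. Then the random variables
\[
\sqrt{\frac{\beta\pi}2}\int\big(h_N(t_l,y)-\EE h_N(t_l,y)\big)\varphi_l(y)\,dy,\qquad 1\leq l\leq m,
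\]
converge jointly, in distribution and in moments, to centered Gaussian variables with covariances
\[
\iint\bG\big((t_l,y),(t_{l'},z)\big)\varphi_l(y)\varphi_{l'}(z)\,dy\,dz .
\]
Moreover, the pairings of $\sqrt{\beta\pi/2}\,(h_N-\EE h_N)$ with finitely many functions in $C_c^\infty((0,1)\times\RR)$ converge in distribution to those of the Gaussian free field on $\Omega$.
\end{theorem}

\begin{proof}
By linearity in the $\varphi_l$, it suffices to treat $X=\sum_lF_{\varphi_l}(x(t_l))$ with distinct times. Suppose first that $\varphi_l\in C_c^\infty(\RR)$. Put
\[
\Lambda_N(s)=\log\EE e^{s(X-\EE X)},\qquad
\mathcal V=\frac2{\beta\pi}\sum_{l,l'}\iint\bG\big((t_l,y),(t_{l'},z)\big)\varphi_l(y)\varphi_{l'}(z)\,dy\,dz .
\]
The derivative $\Lambda_N'(s)$ is the change in the mean of $X$ under the tilt by $e^{sX}$. Proposition \ref{p:mean}, applied to the functions $s\varphi_l$, gives $\Lambda_N'(s)\to s\mathcal V$ for every real $s$. Each $\Lambda_N'$ is nondecreasing, so we may integrate and obtain $\Lambda_N(s)\to s^2\mathcal V/2$. This proves convergence in distribution.

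For general $\varphi_l$, approximate uniformly on $[-L-1,L+1]$ by functions in $C_c^\infty(\RR)$. The limit superior of the variance of the error is small, by Corollary \ref{c:conc} and Theorem \ref{t:lln}. The change in $\mathcal V$ is small, by \eqref{e:sum}. Convergence of moments follows from the exponential bound in Corollary \ref{c:conc}.

Finally, let $\phi\in C_c^\infty((0,1)\times\RR)$. By Corollary \ref{c:conc}, the maps
\[
t\mapsto\int(h_N-\EE h_N)(t,y)\phi(t,y)\,dy
\]
are equicontinuous with values in $L^2$. Their time integrals are thus approximated in $L^2$ by Riemann sums, uniformly in $N$, and the limiting covariance is continuous in the two times. The last assertion follows from the first.
\end{proof}

\begin{example}
Let $a=b$, with half of the particles at $-c$ and half at $c$, where $c\geq1/\sqrt2$. For $\beta=2$ the liquid region consists of the two ellipses
\[
(y\pm c)^2<2t(1-t).
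\]
They touch when $c=1/\sqrt2$, and there the local statistics are those of the tacnode process \cite{DKZ11}. By Theorems \ref{t:lln} and \ref{t:gff}, for every $\beta\geq2$ the height fluctuations in the two ellipses are independent Gaussian free fields. This includes the critical value of $c$.
\end{example}

\noindent\textbf{Remark.} The hypothesis $\beta\geq2$ is used in an essential way in Lemmas \ref{l:V}(4) and \ref{l:resp}(3), through the convexity of the summands of $U$. For $\beta<2$ they are concave. That range, including the real symmetric case $\beta=1$, is not settled here.

\appendix
\section{Technical Results}\label{s:app}

\begin{lemma}\label{l:mtp}
Let $\beta\geq2$, $s>0$ and $z\in\overline\WW$. Then $\partial_i\partial_j\log\big(\Delta(x)^{\beta/2}p_s(x,z)\big)\geq0$ on $\WW$ for $i\neq j$.
\end{lemma}

\begin{proof}
A nonnegative function $g$ is log-supermodular if $g(x\vee x')g(x\wedge x')\geq g(x)g(x')$, with maximum and minimum taken in each coordinate. This property is preserved by products and pointwise limits, and by integrating out variables \cite{KR80}.

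Dyson Brownian motion does not hit $\partial\WW$. So Girsanov's theorem gives, for each $x\in\WW$ and almost every $z\in\WW$,
\[
\Delta(x)^{\beta/2}p_s(x,z)\Delta(z)^{\beta/2}=g_s(x,z)\,\EE\Big[\exp\Big(-\sigma^{-2}\int_0^sU(\omega_r)dr\Big)\mathbf 1_{\{\omega\text{ stays in }\WW\}}\Big].
\]
Here $g_s$ is the transition density of $\sigma B$, and $\omega$ is the corresponding Brownian bridge from $x$ to $z$.

Replace the time integral by a dyadic Riemann sum, and impose the constraint only at the mesh points. The resulting expressions converge to the right side by bounded convergence, since a Brownian bridge almost surely does not touch $\partial\WW$ without leaving $\overline\WW$. Each expression is a finite-dimensional integral of a product of factors $e^{-c(y-y')}$. Here $y,y'$ are two of the coordinates, and $c$ is a convex function with values in $(-\infty,\infty]$. Every such factor is log-supermodular.

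Thus, for given $x,x'\in\WW$, the defining inequality holds for $\Delta^{\beta/2}p_s(\cdot,z)$ for almost every $z$. By continuity it holds for all $z\in\overline\WW$. Its infinitesimal form is the assertion.
\end{proof}

\begin{lemma}\label{l:BD}
Let $x$ be Dyson Brownian motion started at $a$, and let $\mathcal X$ be a bounded measurable function of its path on $[0,1]$. Then
\[
\frac{\sigma^2}N\log\EE\exp\Big(\frac N{\sigma^2}\mathcal X(x)\Big)=\sup_\alpha\EE\Big[\mathcal X(x^\alpha)-\frac1{2N}\int_0^1|\alpha|^2dt\Big].
\]
The supremum is over square integrable controls that are progressively measurable for the filtration of $B$. The process $x^\alpha$ solves $dx=(H+\alpha)dt+\sigma dB$ from $a$.
\end{lemma}

\begin{proof}
The strong solution is a measurable function of $B$. The statement is the variational formula of Bou\'e and Dupuis \cite{BD98}, applied to the composition of $N\mathcal X/\sigma^2$ with that function.
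\end{proof}

\begin{lemma}\label{l:pl}
Fix $t\in(0,1)$ and a real compactly supported distribution $n$ on $\RR$. Define $q_p(\phi)=(n\otimes\rho_t^{\otimes(p-1)})(\phi[y_1,\dots,y_p])$. Then $q_3=2(\Re G)q_2-|G|^2q_1$ on $\Omega_t$.
\end{lemma}

\begin{proof}
Let $g(z)=n((z-\cdot)^{-1})$. The divided difference of $y\mapsto(z-y)^{-1}$ is $\prod_l(z-y_l)^{-1}$. As $\eta\downarrow0$, the Poisson integral $-\frac1\pi\int\phi(x)\Im(x+\ii\eta-y)^{-1}dx$ converges to $\phi(y)$, uniformly together with all its derivatives. Therefore
\[
q_p(\phi)=-\frac1\pi\lim_{\eta\downarrow0}\int\phi(x)\,\Im\big(gG^{p-1}\big)(x+\ii\eta)\,dx .
\]
The function $g$ has a distributional boundary value $g_+$, and $G$ continues analytically across $\Omega_t$. Hence $q_p=-\frac1\pi\Im(G^{p-1}g_+)$ on $\Omega_t$. The lemma follows from $G^2=2(\Re G)G-|G|^2$.
\end{proof}

\end{document}
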